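\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=27mm,top=30mm,bottom=35mm]{geometry}

\newcommand{\dd}{{\mathrm d}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\inv}{\operatorname{inv}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Exactly Solvable Last Passage Percolation\\ with I.I.D.\ Edge Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider oriented last passage percolation on $\Z^2$ with independent weights
on the edges. We find all non-degenerate distributions, bounded from below, for
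which the associated broken line process is self-dual. For identically distributed
weights the answer is a one-parameter family,
$P(a\leqslant k)=\prod_{j>k}\tanh(\varepsilon j)$, the law of the largest part of a
random overpartition. We then solve this model. We give a finite-size formula in
terms of a Schur measure, compute the limit shape, and prove Tracy--Widom
fluctuations, with explicit scale, in every direction. The time constant on the
diagonal is $2\sum_{r\text{ odd}}1/\sinh(r\varepsilon)$.
\end{abstract}

{\small AMS Subject Classifications: 60K35, 82B23, 05E05.

Key words: last passage percolation, time constant, broken line process, Burke's
theorem, Tracy--Widom distribution, overpartitions.}

\section{Introduction}

The purpose of this paper is to exhibit a last passage percolation model which has
nonnegative i.i.d.\ weights on all the edges of $\Z^2$ and can be solved exactly.

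When the weights sit on the vertices, the exponential and geometric laws are
solvable. Their limit shapes go back to Rost~\cite{rost} and to Jockusch, Propp and
Shor~\cite{jps}, and their fluctuations to Johansson~\cite{johansson}. Rolla,
Sidoravicius, Surgailis and Vares~\cite{rssv} derived these shapes from the
self-duality of the \emph{broken line process}, a form of Burke's theorem, and they
proved that no other non-trivial vertex law has this property. Chaumont and
Noack~\cite{cn} obtained a classification of the same kind for polymers.

For weights on the edges, the models solved so far have constant weights in one of
the two directions~\cite{sepp98,martin}, or have dependence between two edges at a
vertex~\cite{bc}. The one i.i.d.\ exception known to us is the Gumbel law, which is
unbounded from below. Its max-stability, exploited by Brunet and Derrida~\cite{bd}
in mean field, turns the planar model into the log-gamma polymer~\cite{sepp12} with
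shape parameter one. (To our recollection this was pointed out by P.~Agarwal.)

Our weights can be described as follows. Fix $0<q<1$. On each edge, toss independent
coins numbered $j=1,2,\dots$, where coin $j$ shows heads with probability
$2q^j/(1+q^j)$. The weight of the edge is the largest $j$ showing heads, or zero if
there is none. Its distribution function is
\begin{equation}\label{eq:Fq}
 F_q(k)=\prod_{j>k}\frac{1-q^j}{1+q^j},\qquad k=0,1,2,\dots
\end{equation}
This is the law of the largest part of an overpartition chosen with probability
proportional to $q^{\text{size}}$, so we call it the \emph{overpartition law}. Write
$q=e^{-2\varepsilon}$, and let $T(m,n)$ be the largest weight of an oriented path
from the origin to $(m,n)$. We shall prove that
\[
 T(n,n)=2n\sum_{r\text{ odd}}\frac1{\sinh r\varepsilon}
 +\Bigl(n\sum_{r\text{ odd}}\frac{r^2}{\sinh r\varepsilon}\Bigr)^{1/3}\chi_n,
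\]
where the sums run over $r=1,3,5,\dots$ and $\chi_n$ converges in law to the GUE
Tracy--Widom distribution. Theorem~\ref{thm:main} gives the corresponding statement
in every direction. As far as we know, this is the first explicit limit shape for
non-degenerate i.i.d.\ nonnegative weights on the edges of $\Z^2$. The family
interpolates between Hammersley's problem ($q\to0$) and the Gumbel model ($q\to1$).

The law~\eqref{eq:Fq} is forced by self-duality. Theorem~\ref{thm:dual} determines,
with no regularity assumption, all self-dual pairs of non-degenerate horizontal and
vertical laws that are bounded from below. They form a two-parameter family, whose
i.i.d.\ members are the laws~\eqref{eq:Fq}, up to an affine map. We do not classify
laws that are unbounded from below, and our fluctuation result concerns one endpoint
at a time.

Self-duality alone does not give the distribution of the passage time. To find it we
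show that the model is an analytic continuation of a coarse-grained stochastic
six-vertex model. The technique, fusion followed by continuation, is well
established~\cite{cp,bw,cmp,bmp}. What is new is that one of the processes it
produces is last passage percolation with i.i.d.\ weights.

Section~\ref{sec:dual} introduces the flow field and characterizes self-duality. In
Section~\ref{sec:law} we compute the law of the number of broken lines that cross a
rectangle. Section~\ref{sec:lpp} contains the limit shape and the fluctuations. Two
auxiliary lemmas are proved in the Appendices. Throughout,
$(z;q)_k=\prod_{0\leqslant j<k}(1-zq^j)$ for $0\leqslant k\leqslant\infty$.

\section{The broken line process with weights on the edges}
\label{sec:dual}

\subsection{Flow fields}

Let $a_{ij}$ be the weight of the edge from $(i-1,j)$ to $(i,j)$, and $b_{ij}$ that
of the edge from $(i,j-1)$ to $(i,j)$. All weights are independent. The $a$'s have
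distribution function $F$ and the $b$'s have distribution function $G$. We assume
that neither law is a point mass and that both are bounded from below. Adding a
constant to all the $a$'s, or to all the $b$'s, changes passage times by
deterministic amounts. So we also assume that both supports have minimum $0$.

Given its values on the two axes, define a function $h$ on $\Z_+^2$ by
\begin{equation}\label{eq:rec}
 h(i,j)=\max\{h(i-1,j)+a_{ij},\ h(i,j-1)+b_{ij}\}.
\end{equation}
Consider the unit square with upper right corner $(i,j)$. Let $U,V$ be the increments
of $h$ along its bottom and left sides, and $U',V'$ those along its top and right
sides. With $a=a_{ij}$ and $b=b_{ij}$, equation~\eqref{eq:rec} reads
\begin{equation}\label{eq:flow}
 U'=\max\{a,\,b+D\},\qquad V'=\max\{b,\,a-D\},\qquad D=U-V.
\end{equation}
In particular $U',V'\geqslant0$ and $U'-V'=U-V$. When the boundary increments are
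nonnegative, the increments of $h$ therefore form a flow field in the sense
of~\cite{rssv}. Its broken lines are the level lines of $h$. The difference from the
vertex model is that the mass $U'\wedge V'$ born in a square now depends on the
incoming flow.

\subsection{Self-duality}

We call $(F,G)$ \emph{self-dual} if there are probability measures $\mu,\nu$ such
that $(U,V,U',V')$ and $(U',V',U,V)$ have the same law when
$(U,V)\sim\mu\times\nu$ is independent of $(a,b)$. The pairs $(U,V)$ and $(U',V')$
have the same difference $D$ and are conditionally independent given $D$. Hence
self-duality is equivalent to the Burke property
\begin{equation}\label{eq:burke}
 (U',V')\sim\mu\times\nu.
\end{equation}
It says that~\eqref{eq:flow} resamples $(U,V)$ conditionally on $U-V$. Growth rules
that are defined by such a resampling were studied by Casse~\cite{casse}; see
also~\cite{general}. The question here is when a maximum of two independent weights
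performs it.

For $0<q<1$ and $s>0$, let $F_{q,s}$ be the law on $\Z_+$ with distribution function
\[
 F_{q,s}(k)=\prod_{j>k}\frac{1-q^j}{1+sq^j},\qquad k=0,1,2,\dots
\]
Thus $F_{q,1}=F_q$.

\begin{theorem}\label{thm:dual}
The pair $(F,G)$ is self-dual if and only if there are $c>0$, $0<q<1$ and $s>0$ such
that $a/c\sim F_{q,s}$ and $b/c\sim F_{q,1/s}$. In particular, $(F,F)$ is self-dual
if and only if $a/c\sim F_q$ for some $c$ and $q$.
\end{theorem}

\begin{proof}
We begin with sufficiency, taking $c=1$. For integers $u,v\geqslant0$ with $u-v=d$,
\begin{align*}
 P(U'=u,V'=v\mid D=d)&=F(u)G(v)-F(u-1)G(v-1)\\
 &=F(u)G(v)\Bigl[1-\frac{(1-q^u)(1-q^v)}{(1+sq^u)(1+q^v/s)}\Bigr]\\
 &=\frac{F(u)}{1+sq^u}\cdot\frac{G(v)}{1+q^v/s}\cdot q^v\,(1+s)(q^d+1/s).
\end{align*}
The point is that the terms $q^{u+v}$ cancel. Put $c_s(u)=(-s;q)_u/(q;q)_u$. This is
a bounded sequence, proportional to $F(u)/(1+sq^u)$. Therefore
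\begin{equation}\label{eq:kernel}
 P(U'=u,V'=v\mid D=d)\ \propto\ c_s(u)\,c_{1/s}(v)\,q^v,
\end{equation}
with a constant that depends only on $d$. For $q<z<1$, take
\begin{equation}\label{eq:stat}
 \mu\{u\}\propto c_s(u)z^u,\qquad \nu\{v\}\propto c_{1/s}(v)(q/z)^v.
\end{equation}
Then~\eqref{eq:kernel} is the conditional law of $\mu\times\nu$ given $u-v=d$,
and~\eqref{eq:burke} follows.

Conversely, assume~\eqref{eq:burke} and let $\pi$ be the law of $D$. The setting is
symmetric under exchanging the two directions, which replaces $D$ by $-D$.

\smallskip\noindent\emph{Step 1: atoms.}
Since $U'\geqslant a$ and $V'\geqslant b$, the variables $U,V$ are nonnegative and
neither is a.s.\ zero. By independence,
$\operatorname{ess\,inf}D<\operatorname{ess\,inf}U$. By~\eqref{eq:flow},
$\operatorname{ess\,inf}U=\max\{0,\operatorname{ess\,inf}D\}$. Hence
$\operatorname{ess\,inf}U=0$, and likewise for $V$. So $D$ takes both signs with
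positive probability, and
\[
 \kappa_1=E\,F(D)>0,\qquad \kappa_2=E\,G(-D)>0.
\]
By~\eqref{eq:flow} and~\eqref{eq:burke}, for every Borel set $B$ and $v\geqslant0$,
\begin{equation}\label{eq:joint}
 P(D\in B,\ V\leqslant v)=G(v)\int_B F(v+x)\,\pi(\dd x).
\end{equation}
As $v\downarrow0$, the law of $D$ given $V\leqslant v$ converges weakly to $\mu$,
because $U$ and $V$ are independent. Computing the same limit
from~\eqref{eq:joint}, and using symmetry, we get
\begin{equation}\label{eq:munu}
 \kappa_1\,\mu(\dd u)=F(u)\,\pi(\dd u),\qquad
 \kappa_2\,\nu(\dd v)=G(v)\,\pi(-\dd v).
\end{equation}
Together, \eqref{eq:joint} and~\eqref{eq:munu} give
\[
 \kappa_1\kappa_2\,G(v)\leqslant\kappa_2\,\nu[0,v]
 \leqslant G(0)\,\pi\{0\}+G(v)\,\pi[-v,0).
\]
For small $v>0$ we have $\pi[-v,0)<\kappa_1\kappa_2$ and $G(v)>0$. So $G(0)>0$ and
$\pi\{0\}>0$, and by symmetry $F(0)>0$. Computing $\nu\{0\}$ from~\eqref{eq:joint}
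and from~\eqref{eq:munu} shows that $\pi\{0\}=\kappa_1\kappa_2$.

Given $D=0$, the law of $U$ is purely atomic, since $U$ and $V$ are independent. This
is also the law of $\max\{a,b\}$, which dominates the measures $G(0)\,\dd F$ and
$F(0)\,\dd G$. Hence $F$ and $G$ are purely atomic, and each has a positive atom.

\smallskip\noindent\emph{Step 2: a functional equation.}
Put
\[
 C(d)=\frac{\pi\{d\}}{\pi\{0\}},\qquad
 \rho(u)=\frac{F(u-)}{F(u)},\qquad \tau(v)=\frac{G(v-)}{G(v)}.
\]
The functions $\rho,\tau$ vanish at $0$, take values in $(0,1]$ on $(0,\infty)$, and
tend to $1$ at infinity. They are less than $1$ exactly at the atoms of $F$ and $G$,
respectively. By~\eqref{eq:burke},
$\mu\{u\}\nu\{v\}=\pi\{u-v\}\,[F(u)G(v)-F(u-)G(v-)]$. Using~\eqref{eq:munu}, this
becomes
\begin{equation}\label{eq:fe}
 C(u)\,C(-v)=C(u-v)\,[1-\rho(u)\tau(v)],\qquad u,v\geqslant0.
\end{equation}

Let $\Gamma=\{d:C(d)>0\}$ and $\Gamma_+=\Gamma\cap[0,\infty)$. We claim that $\Gamma$
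is a group. For $u,v\geqslant0$, equation~\eqref{eq:fe} gives two implications:
\begin{enumerate}
\item[(a)] if $u,-v\in\Gamma$, then $u-v\in\Gamma$ and $\rho(u)\tau(v)<1$;
\item[(b)] if $u-v\in\Gamma$ and $\rho(u)\tau(v)<1$, then $u,-v\in\Gamma$.
\end{enumerate}
Taking $u=v$ in (b) shows that all atoms of $F$ and $G$ lie in $\Gamma$. If $v_0>0$ is
an atom of $G$, then (b) gives $\Gamma_++v_0\subseteq\Gamma$. So $\Gamma$ is unbounded
above, and by symmetry it is unbounded below.

By (a), either $\rho<1$ on $\Gamma_+$, or $\tau(v)<1$ for all $v\geqslant0$ with
$-v\in\Gamma$. By symmetry we may suppose the former. Let $u\in\Gamma_+$ and
$d\in\Gamma$ with $d\leqslant0$. Then (b), with $v=u-d$, gives $d-u\in\Gamma$. In
particular $-\Gamma_+\subseteq\Gamma$. If we choose $u\geqslant-d$, then
$u+d\in\Gamma_+$ by (a). Hence $-u-d\in\Gamma$, and so $-d\in\Gamma$ by (a) again.
Thus $\Gamma=-\Gamma$. We have also seen that $\Gamma$ contains the sum of two
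elements of opposite signs and the sum of two nonpositive elements. This proves the
claim.

\smallskip\noindent\emph{Step 3: solution.}
Fix $\delta\in\Gamma$ with $\delta>0$, and put $r=\rho(\delta)$, $t=\tau(\delta)$.
Then $0<rt<1$. For $u,v\in\Gamma_+$, write $x=\rho(u+\delta)$ and $y=\tau(v+\delta)$.
By~\eqref{eq:fe},
\begin{align*}
 C(u+\delta)C(-\delta)&=C(u)(1-tx), & C(\delta)C(-v-\delta)&=C(-v)(1-ry),\\
 C(\delta)C(-\delta)&=1-rt, & C(u+\delta)C(-v-\delta)&=C(u-v)(1-xy).
\end{align*}
The product of the left-hand sides is the same in the two lines. One more use
of~\eqref{eq:fe} gives
\[
 [1-\rho(u)\tau(v)](1-tx)(1-ry)=(1-rt)(1-xy),
\]
that is,
\[
 \rho(u)\tau(v)=\frac{x-r}{1-tx}\cdot\frac{y-t}{1-ry}.
\]
The variables $u$ and $v$ separate. So there is $k\neq0$ such that, for all
$u,v\in\Gamma_+$,
\[
 x-r=k\,\rho(u)(1-tx),\qquad y-t=k^{-1}\tau(v)(1-ry).
\]
Letting $u\to\infty$ gives $1-r=k(1-t)$. Since $rt<1$, it follows that $r,t<1$ and
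$k>0$.

We have found that $\rho(u+\delta)$ is the image of $\rho(u)$ under the M\"obius map
$z\mapsto(r+kz)/(1+tkz)$. This map fixes $1$ and $-1/s$, where $s=tk/r>0$. In the
coordinate $w(z)=(1-z)/(1+sz)$ it is therefore multiplication by a constant, which we
compute at $z=0$:
\begin{equation}\label{eq:mobius}
 w(\rho(u+\delta))=q\,w(\rho(u)),\qquad q=w(r)=\frac{(1-r)(1-t)}{1-rt}\in(0,1).
\end{equation}
The same holds for $\tau$, with the same $q$ and with $1/s$ in place of $s$.

The function $w$ is nonnegative and decreasing on $[0,1]$, so
$\rho(u+\delta)\geqslant\rho(u)$. As $\delta$ was arbitrary, $\rho$ is nondecreasing
on $\Gamma_+$. Every point of $\Gamma\cap[0,\delta]$ is then an atom of $F$ of mass at
least $F(0)(1-r)$, so there are finitely many such points. Hence $\Gamma=c\Z$ for some
$c>0$. Taking $\delta=c$ in~\eqref{eq:mobius} and starting from $\rho(0)=\tau(0)=0$,
we obtain
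\[
 \rho(jc)=\frac{1-q^j}{1+sq^j},\qquad \tau(jc)=\frac{1-q^j}{1+q^j/s}.
\]
Since $F$ and $G$ are carried by $c\Z_+$, this identifies them. Finally, $F=G$ forces
$s=1$.
\end{proof}

\section{The number of broken lines crossing a rectangle}
\label{sec:law}

From now on $F=G=F_q$. Let $H$ be the solution of~\eqref{eq:rec} that vanishes on the
axes. Then $H(m,n)$ is the number of broken lines that cross $[0,m]\times[0,n]$ when
no flow enters through the axes. It is also the last passage time from the origin to
$(m,n)$ when the weights on the axes are replaced by zero.

\subsection{A formula in terms of Schur functions}

For a power series $f(z)=\sum_k h_kz^k$ with $h_0=1$, and a partition $\lambda$, write
$s_\lambda[f]=\det(h_{\lambda_i-i+j})$ for the corresponding specialization of the
Schur function. We refer to~\cite[Chapter~I]{macdonald} for standard facts. Put
\[
 A_\alpha(z)=\prod_{j\geqslant0}\frac{1+q^{j+1/2}z}{1-\alpha q^{j+1/2}z},
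 \qquad A=A_1.
\]
Let $X$ be the list of variables $q^{j+1/2}$, $j\geqslant0$, each repeated $m$ times,
and let a prime denote the conjugate partition. Then
$s_\lambda[A_\alpha^m]=\sum_\kappa\alpha^{|\kappa|}s_\kappa(X)s_{\lambda'/\kappa'}(X)$
is a polynomial in $\alpha$ with nonnegative coefficients. On the bidisc
\[
 \Omega=\{(\alpha,\beta)\in\mathbb C^2:\ |\alpha|,|\beta|<q^{-1/2}\},
\]
the Cauchy identity reads
\begin{equation}\label{eq:cauchy}
 \sum_\lambda s_\lambda[A_\alpha^m]\,s_\lambda[A_\beta^n]=Z_{\alpha,\beta}:=
 \exp\Bigl(mn\sum_{r\geqslant1}
 \frac{q^r(\alpha^r-(-1)^r)(\beta^r-(-1)^r)}{r(1-q^r)^2}\Bigr).
\end{equation}
By the positivity of the coefficients, the sum over $\lambda$ converges absolutely and
locally uniformly on $\Omega$. In particular
\begin{equation}\label{eq:schur}
 P_{m,n}(\lambda)=Z_{1,1}^{-1}\,s_\lambda[A^m]\,s_\lambda[A^n]
\end{equation}
is a probability measure on partitions, a Schur measure in the sense
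of~\cite{okounkov}. We write $E_{m,n}$ for its expectation.

\begin{theorem}\label{thm:exact}
For all $m,n\geqslant1$ and $\xi>0$,
\begin{equation}\label{eq:exact}
 E\prod_{i\geqslant1}\frac1{1+\xi q^{\,i-1-H(m,n)}}
 =E_{m,n}\prod_{i\geqslant1}\frac1{1+\xi q^{\,i-1-\lambda_i}}.
\end{equation}
\end{theorem}

The proof occupies the rest of this section. We extend both sides to holomorphic
functions on $\Omega$, and check that they agree at the points $(-q^I,-q^J)$, for all
integers $I,J\geqslant1$.

\subsection{A two-parameter transition kernel}

Put $p_\alpha(u)=\prod_{0\leqslant j<u}(\alpha+q^j)/(q;q)_u$. For integers
$d,v\geqslant0$ and $(\alpha,\beta)\in\Omega$, define
\[
 K_{\alpha,\beta}(d+v,v)=
 \frac{(q\alpha\beta;q)_\infty\,(q^{d+v+1};q)_\infty}
      {(-q\alpha;q)_\infty\,(-q^{d+1}\beta;q)_\infty}\;
 q^v\,p_\beta(v)\prod_{j=d}^{d+v-1}(\alpha+q^j).
\]
For $u<v$, set $K_{\alpha,\beta}(u,v)=K_{\beta,\alpha}(v,u)$. These functions are
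holomorphic on $\Omega$. On each compact subset,
$|K_{\alpha,\beta}(u,v)|\leqslant C^{1+u\wedge v}$ for some constant $C$. The
$q$-Gauss sum~\cite[(1.5.1)]{gr} states that
\[
 \sum_{v\geqslant0}\frac{(a;q)_v(b;q)_v}{(q;q)_v(c;q)_v}\Bigl(\frac c{ab}\Bigr)^v
 =\frac{(c/a;q)_\infty(c/b;q)_\infty}{(c;q)_\infty(c/ab;q)_\infty},
 \qquad |c/ab|<1.
\]
Taking $a=-q^d/\alpha$, $b=-1/\beta$ and $c=q^{d+1}$ shows that $K_{\alpha,\beta}$
sums to one on each line $u-v=d$. Moreover, on such a line
\begin{equation}\label{eq:prop}
 K_{\alpha,\beta}(u,v)\ \propto\ p_\alpha(u)\,p_\beta(v)\,q^v,
\end{equation}
provided that $p_\alpha(d)\neq0$ if $d\geqslant0$, and $p_\beta(-d)\neq0$ if $d<0$.

Two cases matter to us. Since $p_1=c_1$, the kernel $K_{1,1}$ is the
kernel~\eqref{eq:kernel} of our model. If $\alpha=-q^I$, then
$p_\alpha(u)=q^{u(u-1)/2}\qbin Iu$, where $\qbin Iu$ is the Gaussian binomial
coefficient, which vanishes for $u>I$. So for $(\alpha,\beta)=(-q^I,-q^J)$ and
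$-J\leqslant d\leqslant I$, on the line $u-v=d$ we have
\begin{equation}\label{eq:hyper}
 K_{\alpha,\beta}(u,v)\ \propto\ q^{uv}\qbin Iu\qbin Jv .
\end{equation}

Fix $m,n$ and define
\[
 W_{\alpha,\beta}(k)=\sum_h\prod_{i=1}^m\prod_{j=1}^n
 K_{\alpha,\beta}\bigl(h(i,j)-h(i-1,j),\ h(i,j)-h(i,j-1)\bigr).
\]
The sum is over the integer arrays $h$ on $[0,m]\times[0,n]$ that vanish on the axes,
are nondecreasing in each coordinate, and satisfy $h(m,n)=k$. There are at most
$(k+1)^{mn}$ of them. Hence $W_{\alpha,\beta}(k)$ is holomorphic on $\Omega$ and,
locally uniformly, grows at most exponentially in $k$. By construction,
\begin{equation}\label{eq:W11}
 W_{1,1}(k)=P(H(m,n)=k).
\end{equation}

\subsection{Blocks of the six-vertex model}

For $0<z<1$, let $R(z)$ be the following random operation on two binary letters:
\[
 10\to01\ \text{ with probability }\ \frac{1-z}{1-qz},\qquad
 01\to10\ \text{ with probability }\ \frac{q(1-z)}{1-qz}.
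\]
In all other cases the pair is left unchanged.

The \emph{stochastic six-vertex model} lives on a grid with $M$ columns and $N$ rows,
which carry positive parameters $x_i$ and $y_j$ with $x_iy_j<1$. Each edge receives a
letter. The edges entering from the left receive $1$, and those entering from below
receive $0$. At the vertex $(i,j)$, the pair of letters (top, right) is obtained by
applying $R(x_iy_j)$ to the pair (left, bottom). Let $\ell(i,j)$ be the number of ones
on the top edges of the vertices $(1,j),\dots,(i,j)$, with $\ell=0$ on the axes. Since
ones are conserved, $\ell(i,j)-\ell(i,j-1)$ is the indicator of a zero on the right
edge of $(i,j)$.

\begin{proposition}[Borodin~\cite{borodin}; Borodin, Bufetov and Wheeler~\cite{bbw}]
\label{prop:borodin}
For every $\zeta\in\R$,
\[
 E\prod_{i=\ell(M,N)+1}^M(1+\zeta q^{M-i})
 =\prod_{i,j}(1-x_iy_j)\sum_\lambda s_\lambda(x)s_\lambda(y)
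 \prod_{i=1}^M(1+\zeta q^{\lambda_i+M-i}).
\]
\end{proposition}

In the language of those papers, $\ell(M,N)$ is distributed as the length of a
partition under the Hall--Littlewood measure with variables $x,y$ and parameter $q$.
The mean of $\prod_{i\leqslant M}(1+\zeta p^{\lambda_i}q^{M-i})$ under the Macdonald
measure with parameters $(p,q)$ does not depend on $p$. The two sides above are the
cases $p=0$ and $p=q$.

We now take $M=mI$ and $N=nJ$, and cut the grid into blocks of $I$ columns and $J$
rows. In each block the column parameters are $q^{1/2},q^{3/2},\dots,q^{I-1/2}$ from
left to right, and the row parameters are $q^{1/2},q^{3/2},\dots,q^{J-1/2}$ from top
to bottom.

\begin{proposition}\label{prop:fusion}
With these parameters, $P(\ell(mI,nJ)=k)=W_{-q^I,-q^J}(k)$.
\end{proposition}

For a binary word, let $\inv$ be the number of pairs of positions at which a $1$
precedes a $0$. We call a random word \emph{balanced} if it has a fixed length $k$ and
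a fixed number $r$ of ones, and its law is proportional to $q^{\inv}$. The normalizing
constant is $\qbin kr$. Cut a balanced word of length $I+J$ after $I$ letters. Let $u$
be the number of ones in the first piece and $v$ the number of zeros in the second.
Exactly $uv$ inversions straddle the cut. So $(u,v)$ has the law~\eqref{eq:hyper}, and
given $(u,v)$ both pieces are balanced.

Let $R_k$ denote $R(q^k)$ acting on positions $k,k+1$ of a word. The next lemma is a
probabilistic form of Jimbo's factorization of the $q$-symmetrizer~\cite{jimbo}. A
direct proof is given in Appendix~\ref{app:insert}.

\begin{lemma}\label{lem:insert}
Append a fixed letter to a balanced word of length $k$, and apply
$R_k,R_{k-1},\dots,R_1$ in this order. The resulting word is balanced.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:fusion}]
Consider one block. Read its input as a word: first the $J$ left edges from top to
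bottom, then the $I$ bottom edges from left to right. The vertex in column $i$ and in
the $j$-th row from the top has parameter $q^{i+j-1}$ and acts as $R_{i+j-1}$. So
column $i$ applies $R_{J+i-1},\dots,R_i$, in this order. After all $I$ columns have
acted, the first $I$ letters are the top edges, and the last $J$ letters are the right
edges from top to bottom.

Suppose that the bottom input is fixed and the left input is balanced. After column
$i$, insert the extra operations $R_{i-1},\dots,R_1$. They touch only the first $i$
letters, which later columns do not read. So they affect neither the right output nor
the number of ones in the top output. With these extra operations,
Lemma~\ref{lem:insert}, applied $I$ times, shows that the whole output word is
balanced. Hence, in the original block, the number $u$ of ones on the top and the
number $v$ of zeros on the right have the law~\eqref{eq:hyper}. Given $(u,v)$, the
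right output is balanced.

Now treat one row of blocks, conditionally on everything below it, from left to right.
The left input of the first block consists of ones, so it is balanced. By induction,
the left input of each block is balanced given the pairs $(u,v)$ of the previous blocks
in the row. These pairs are the increments of the array $(i,j)\mapsto\ell(iI,jJ)$. So
this array evolves according to the kernel $K_{-q^I,-q^J}$.
\end{proof}

\subsection{Analytic continuation}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
In Proposition~\ref{prop:borodin}, put $\zeta=\xi q^{-M}$ and divide both sides by
$\prod_{j\geqslant-M}(1+\xi q^j)$. For a partition with at most $M$ parts, the sets
$\{\lambda_i-i:1\leqslant i\leqslant M\}$ and $\{i-1-\lambda_i':i\geqslant1\}$ form a
partition of $\{j\in\Z:j\geqslant-M\}$; see~\cite[I.(1.7)]{macdonald}. We get
\[
 E\,\frac1{(-\xi q^{-\ell(M,N)};q)_\infty}
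 =\prod_{i,j}(1-x_iy_j)\sum_\lambda s_\lambda(x)s_\lambda(y)
 \prod_{i\geqslant1}\frac1{1+\xi q^{\,i-1-\lambda_i'}}.
\]
Replace $\lambda$ by $\lambda'$, and use $s_{\lambda'}(x)=s_\lambda[\prod_i(1+x_iz)]$.
For our block parameters, $\prod_i(1+x_iz)=A_{-q^I}(z)^m$ and
$\prod_j(1+y_jz)=A_{-q^J}(z)^n$. By Proposition~\ref{prop:fusion}, the identity
\begin{equation}\label{eq:cont}
 \sum_{k\geqslant0}\frac{W_{\alpha,\beta}(k)}{(-\xi q^{-k};q)_\infty}
 =\frac1{Z_{\alpha,\beta}}\sum_\lambda s_\lambda[A_\alpha^m]\,s_\lambda[A_\beta^n]
 \prod_{i\geqslant1}\frac1{1+\xi q^{\,i-1-\lambda_i}}
\end{equation}
therefore holds at $(\alpha,\beta)=(-q^I,-q^J)$, for all $I,J\geqslant1$.

The left-hand side is holomorphic on $\Omega$, because
$(-\xi q^{-k};q)_\infty\geqslant\xi^kq^{-k(k+1)/2}$. So is the right-hand side,
by~\eqref{eq:cauchy} and because the last product lies in $[0,1]$. The points $-q^I$
accumulate at $0$. The identity theorem, applied to one variable at a time,
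extends~\eqref{eq:cont} to all of $\Omega$. By~\eqref{eq:W11}, the case
$\alpha=\beta=1$ is~\eqref{eq:exact}.
\end{proof}

\section{Last passage percolation with overpartition weights}
\label{sec:lpp}

For general i.i.d.\ vertex weights, the planar shape function was recently shown to be
differentiable~\cite{jrs} and has been determined up to constant factors~\cite{bsv}.
No formula is known for it. For overpartition weights on the edges, both the shape and
the scale of the fluctuations can be written in terms of one series.

Recall that $q=e^{-2\varepsilon}$. Put $\varepsilon_j=(2j+1)\varepsilon$, so that
\begin{equation}\label{eq:coth}
 A(e^\zeta)=\prod_{j\geqslant0}\coth\frac{\varepsilon_j-\zeta}2 .
\end{equation}
For $\Re\zeta<\varepsilon$, the logarithmic derivative of this function is
\begin{equation}\label{eq:phi}
 \varphi(\zeta)=\sum_{j\geqslant0}\frac1{\sinh(\varepsilon_j-\zeta)}
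 =\sum_{r\text{ odd}}\frac{e^{r\zeta}}{\sinh r\varepsilon}.
\end{equation}
On $(-\varepsilon,\varepsilon)$ we have $\varphi>0$ and $\varphi''>0$, and
$\varphi\to\infty$ at $\varepsilon$. So for $x,y>0$ the minimum
\begin{equation}\label{eq:g}
 g(x,y)=\min_{|\theta|<\varepsilon}\,[\,x\varphi(\theta)+y\varphi(-\theta)\,]
\end{equation}
is attained at a unique point $\theta=\theta(x,y)$, which depends smoothly on $x/y$.
With this $\theta$, let
\[
 \sigma(x,y)=\Bigl(\frac{x\varphi''(\theta)+y\varphi''(-\theta)}2\Bigr)^{1/3}.
\]
The GUE Tracy--Widom distribution~\cite{tw} is
$F_{\rm GUE}(t)=\det(1-\Ai_t^2)$, where $\Ai_t$ is the operator on $L^2(\R_+)$ with
kernel $\Ai(t+u+v)$.

\begin{theorem}\label{thm:main}
Let the edges of $\Z^2$ carry i.i.d.\ weights with law $F_q$, and let $x,y>0$. Then
almost surely
\[
 \lim_{N\to\infty}\frac1N\,T(\lfloor Nx\rfloor,\lfloor Ny\rfloor)=g(x,y).
\]
Moreover, if $m/N\to x$ and $n/N\to y$, then for every $t\in\R$,
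\begin{equation}\label{eq:tw}
 \lim_{N\to\infty}P\Bigl\{\frac{T(m,n)-g(m,n)}{\sigma(m,n)}\leqslant t\Bigr\}
 =F_{\rm GUE}(t).
\end{equation}
\end{theorem}

Formula~\eqref{eq:g} has the same meaning as its counterpart in~\cite{rssv}. For $s=1$
and $z=e^{\theta-\varepsilon}$, the $q$-binomial theorem shows that the stationary
boundary conditions~\eqref{eq:stat} have means $\varphi(\theta)$ and
$\varphi(-\theta)$. Under these boundary conditions, the mean number of broken lines
crossing the rectangle is $m\varphi(\theta)+n\varphi(-\theta)$, and $g$ is the smallest
of these values. The proof below does not rely on this remark. In it, $\theta$ appears
as a double critical point, and the analysis follows the usual saddle point method for
Schur measures.

The global information we need is the following lemma, proved in
Appendix~\ref{app:path}. For fixed $x,y>0$, put
\[
 \Psi(\zeta)=x\log|A(e^\zeta)|-y\log|A(e^{-\zeta})|-g(x,y)\Re\zeta .
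\]

\begin{lemma}\label{lem:path}
Let $\theta=\theta(x,y)$. There is a polygonal path $\gamma$ that leaves $\theta$ in
the direction $e^{\ii\pi/3}$ and ends on the line $\Im\zeta=\pi$, such that all its
points other than $\theta$ satisfy
\[
 \Re\zeta>\theta,\qquad 0<\Im\zeta\leqslant\pi,\qquad \Psi(\zeta)<\Psi(\theta).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\theta_N$, $g_N$, $\sigma_N$ for the values of $\theta$, $g$, $\sigma$ at
$(m,n)$. Then $\theta_N\to\theta(x,y)$, $g_N/N\to g(x,y)$ and
$\sigma_N^3/N\to\sigma(x,y)^3$. We prove~\eqref{eq:tw} first for $\lambda_1$ under
$P_{m,n}$, then for $H(m,n)$, and finally for $T(m,n)$.

\smallskip\noindent\emph{Step 1: the determinant.}
Let $f(\zeta)=A(e^\zeta)^mA(e^{-\zeta})^{-n}$ and
\[
 B_k=\frac1{2\pi\ii}\int_{\theta_N-\ii\pi}^{\theta_N+\ii\pi}
 f(\zeta)e^{-k\zeta}\,\dd\zeta .
\]
These are the Laurent coefficients of $A(z)^m/A(1/z)^n$ in the annulus
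$q^{1/2}<|z|<q^{-1/2}$. A tilde will mean that $m$ and $n$ are exchanged. This leaves
$g_N$ and $\sigma_N$ unchanged, replaces $\theta_N$ by $-\theta_N$, and replaces
$f(\theta_N)$ by its reciprocal. The determinantal formula for Schur
measures~\cite{okounkov,bo} states that
\begin{equation}\label{eq:fred}
 P_{m,n}(\lambda_1\leqslant k)=\det(1-L)_{\ell^2\{k,k+1,\dots\}},\qquad
 L(i,j)=\sum_{l\geqslant1}B_{i+l}\tilde B_{j+l}.
\end{equation}
Put $\mathcal B_k=\sigma_Ne^{k\theta_N}B_k/f(\theta_N)$. Conjugating $L$ does not
change the Fredholm series, and
\begin{equation}\label{eq:conj}
 e^{\theta_N(i-j)}L(i,j)
 =\sigma_N^{-2}\sum_{l\geqslant1}\mathcal B_{i+l}\tilde{\mathcal B}_{j+l}.
\end{equation}

\smallskip\noindent\emph{Step 2: the saddle point.}
Write $k=g_N+t\sigma_N$. We claim that, for each $t_0\in\R$ and all large $N$,
\begin{equation}\label{eq:airy}
 |\mathcal B_k|\leqslant C(t_0)\,e^{-t}\ \text{ for }t\geqslant t_0,
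 \qquad\text{and}\qquad
 \mathcal B_k-\Ai(t)\to0\ \text{ uniformly for bounded }t.
\end{equation}

Translate the path of Lemma~\ref{lem:path} so that it starts at $\theta_N$, and add its
mirror image in the real axis. Near $\theta_N$, cut the corner by the vertical segment
joining the points $\theta_N+2e^{\pm\ii\pi/3}/\sigma_N$. Call the result $\gamma_N$,
oriented upwards. For large $N$,
\begin{equation}\label{eq:right}
 \Re(\zeta-\theta_N)\geqslant1/\sigma_N\qquad\text{on }\gamma_N.
\end{equation}
By~\eqref{eq:coth}, the only poles of $f$ with $\Re\zeta>-\varepsilon$ and
$|\Im\zeta|\leqslant\pi$ are the real points $\varepsilon_j$. The integrand defining
$B_k$ is $2\pi\ii$-periodic. So we may move the contour to $\gamma_N$:
\[
 \mathcal B_k=\frac{\sigma_N}{2\pi\ii}\int_{\gamma_N}
 Q_N(\zeta)\,e^{-t\sigma_N(\zeta-\theta_N)}\,\dd\zeta,\qquad
 Q_N(\zeta)=\frac{f(\zeta)}{f(\theta_N)}\,e^{-g_N(\zeta-\theta_N)}.
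\]
Near $\theta_N$, the derivative of $\log Q_N$ is
$m\varphi(\zeta)+n\varphi(-\zeta)-g_N$. By~\eqref{eq:g} it has a double zero at
$\theta_N$. Therefore
\[
 \log Q_N(\zeta)=\tfrac13\sigma_N^3(\zeta-\theta_N)^3+O(N|\zeta-\theta_N|^4).
\]
Fix a small $\delta>0$. On the two initial rays, up to distance $\delta$ from
$\theta_N$, we have $|Q_N(\zeta)|\leqslant\exp(-\sigma_N^3|\zeta-\theta_N|^3/6)$. On
the vertical segment, which has length $O(1/\sigma_N)$, the function $Q_N$ is bounded.
On the rest of $\gamma_N$ we have $|Q_N|\leqslant e^{-cN}$ for some $c>0$. Indeed,
$|Q_N(\zeta+\theta_N-\theta)|^{1/N}$ converges to $e^{\Psi(\zeta)-\Psi(\theta)}$
uniformly on $\gamma$, and Lemma~\ref{lem:path} applies.

For $t\geqslant0$, the factor $e^{-t\sigma_N(\zeta-\theta_N)}$ has modulus at most
$e^{-t}$, by~\eqref{eq:right}. For $t_0\leqslant t\leqslant0$, its modulus is at most
$e^{|t_0|\sigma_N|\zeta-\theta_N|}$. Since $\sigma_N=o(N)$, the first part
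of~\eqref{eq:airy} follows. For the second part, substitute
$w=\sigma_N(\zeta-\theta_N)$ and use dominated convergence, together with
\[
 \Ai(t)=\frac1{2\pi\ii}\int_{e^{-\ii\pi/3}\infty}^{e^{\ii\pi/3}\infty}
 e^{w^3/3-tw}\,\dd w .
\]
This proves the claim. It holds equally for $\tilde{\mathcal B}$.

Now fix $t$ and take $k=\lfloor g_N+t\sigma_N\rfloor$ in~\eqref{eq:fred}. Identify
sequences with step functions of mesh $1/\sigma_N$. Then~\eqref{eq:conj} becomes the
product of the two operators on $L^2(\R_+)$ with kernels
\[
 \mathcal B_{k+1+\lfloor\sigma_Nu\rfloor+\lfloor\sigma_Nv\rfloor}
 \qquad\text{and}\qquad
 \tilde{\mathcal B}_{k+1+\lfloor\sigma_Nu\rfloor+\lfloor\sigma_Nv\rfloor}.
\]
By~\eqref{eq:airy}, both converge to $\Ai_t$ in Hilbert--Schmidt norm. Their product
therefore converges in trace norm, and
\begin{equation}\label{eq:twschur}
 P_{m,n}(\lambda_1\leqslant g_N+t\sigma_N)\to F_{\rm GUE}(t).
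\end{equation}

\smallskip\noindent\emph{Step 3: from $\lambda_1$ to $H$.}
The functions $\Phi(k)=1/(-q^k;q)_\infty$ and $\Phi_0(k)=1/(1+q^k)$ are distribution
functions on $\R$. Take $\xi=q^k$ in Theorem~\ref{thm:exact}. We bound the product on
the right-hand side from below using $\lambda_i\leqslant\lambda_1$, and from above by
its first factor:
\[
 E_{m,n}\Phi(k-\lambda_1)\ \leqslant\ E\,\Phi(k-H(m,n))\ \leqslant\
 E_{m,n}\Phi_0(k-\lambda_1).
\]
Let $k=g_N+t\sigma_N$. Since $\sigma_N\to\infty$ and $F_{\rm GUE}$ is continuous, both
outer terms tend to $F_{\rm GUE}(t)$, by~\eqref{eq:twschur}. The middle term equals
$P(H(m,n)+Y\leqslant k)$, where $Y$ is independent of $H$ and has distribution function
$\Phi$. As $Y/\sigma_N\to0$, we obtain~\eqref{eq:tw} with $H$ in place of $T$.

\smallskip\noindent\emph{Step 4: from $H$ to $T$.}
The weights are nonnegative, so $H(m,n)\leqslant T(m,n)$. On the other hand, $T(m,n)$
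has the law of the last passage time from $(1,1)$ to $(m+1,n+1)$, which is at most
$H(m+1,n+1)$. Since $g(m+1,n+1)-g_N=O(1)$ and $\sigma(m+1,n+1)/\sigma_N\to1$, this
proves~\eqref{eq:tw}.

For positive integers $x,y$, the superadditive ergodic theorem shows that $T(Nx,Ny)/N$
converges almost surely. By~\eqref{eq:tw}, the limit is $g(x,y)$. The case of real
$x,y>0$ follows, because $T$ is nondecreasing in each coordinate and $g$ is homogeneous
and continuous.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:insert}}
\label{app:insert}

We use induction on $k$. There is nothing to prove for $k=0$. A balanced word of length
$k\geqslant1$ with $r$ ones ends in $1$ with probability
\[
 \qbin{k-1}{r-1}\Big/\qbin kr=\frac{1-q^r}{1-q^k}.
\]
If the appended letter is $0$, then after $R_k$ the last letter is $1$ with probability
\[
 \frac{1-q^r}{1-q^k}\cdot\frac{1-q^k}{1-q^{k+1}}=\frac{1-q^r}{1-q^{k+1}}.
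\]
If the appended letter is $1$, then after $R_k$ the last letter is $0$ with probability
\[
 \frac{q^r-q^k}{1-q^k}\cdot\frac{q(1-q^k)}{1-q^{k+1}}
 =1-\frac{1-q^{r+1}}{1-q^{k+1}}.
\]
In both cases the last letter has the law that it has in a balanced word of length
$k+1$, and it is not touched again.

Given the last two letters after $R_k$, the first $k-1$ letters are still balanced. By
the induction hypothesis, the operations $R_{k-1},\dots,R_1$ make the first $k$ letters
balanced, conditionally on the last one. Together with the law of the last letter, this
says that the whole word is balanced.

\section{Proof of Lemma~\ref{lem:path}}
\label{app:path}

Let $\Lambda$ be a large multiple of $2\varepsilon$. By~\eqref{eq:coth} and the
inequality $|\coth w|\leqslant\coth|\Re w|$, we have $|A(e^\zeta)|\leqslant A(1)^2$ on
the line $\Re\zeta=\Lambda$. On this line $A(e^{-\zeta})\to1$ uniformly as
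$\Lambda\to\infty$. Since $g(x,y)>0$, we can fix $\Lambda$ so that $\Psi<\Psi(\theta)$
on the whole line.

Consider the closed rectangle
\[
 \Sigma=\{\theta\leqslant\Re\zeta\leqslant\Lambda,\ 0\leqslant\Im\zeta\leqslant\pi\}.
\]
The map $\Psi:\Sigma\to[-\infty,\infty]$ is continuous. It equals $+\infty$ at the
points $\varepsilon_j$ of the bottom side, and $-\infty$ at the points
$\varepsilon_j+\ii\pi$ of the top side. Near every other point of $\Sigma$ it is
harmonic and not constant. As $u\downarrow0$,
\[
 \Psi(\theta+ue^{\ii\pi/3})=\Psi(\theta)-\tfrac13\sigma(x,y)^3u^3+O(u^4).
\]
So the points $\theta+ue^{\ii\pi/3}$ with small $u>0$ lie in one connected component
$\mathcal O$ of the relatively open set $\{\zeta\in\Sigma:\Psi(\zeta)<\Psi(\theta)\}$.

Let $\zeta_0$ minimize $\Psi$ over the closure of $\mathcal O$. Then
$\Psi(\zeta_0)<\Psi(\theta)$, so $\zeta_0\in\mathcal O$, and $\zeta_0$ is a local
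minimum of $\Psi$ in $\Sigma$. Suppose that it lies neither on the top side nor on the
right side. By the minimum principle, it is not an interior point. It is not in the
interior of the bottom side either, for the same reason, because
$\Psi(\bar\zeta)=\Psi(\zeta)$. The remaining possibility is $\zeta_0=\theta+\ii v$ with
$0<v<\pi$. At such a point, by~\eqref{eq:phi} and~\eqref{eq:g}, the derivative of
$\Psi$ in the inward direction is
\[
 \Re\bigl[x\varphi(\theta+\ii v)+y\varphi(-\theta-\ii v)\bigr]-g(x,y)
 =\sum_{r\text{ odd}}\frac{xe^{r\theta}+ye^{-r\theta}}{\sinh r\varepsilon}\,
 (\cos rv-1)<0.
\]
This is impossible at a local minimum.

So $\mathcal O$ meets the top side or the right side. In the second case it contains
the whole right side, so it meets the top side in any case. Since $\mathcal O$ is
connected and relatively open in the rectangle, its intersection with the interior of
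$\Sigma$ is open and connected. We can therefore continue the initial ray by a
polygonal path in this intersection, ending at a point of $\mathcal O$ on the top side
with $\Re\zeta>\theta$. This is the required path.

\end{document}
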